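\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hive}{\mathcal{H}}
\newcommand{\Prob}{\mathcal{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\dist}{\operatorname{dist}}

\title{Hives and Frustrated HCIZ Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the free energy converges, at every real coupling and at a
polynomial rate, for a class of multi-matrix HCIZ integrals whose interaction
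graphs contain cycles. The class includes the general three-matrix integral,
integrals on distance-hereditary graphs, gradient models on series-parallel
graphs, and moment map models on arbitrary quivers. The proof compares two
finite dimensions directly, using the hive model and the Brunn--Minkowski
inequality.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\setcounter{section}{-1}

\section{Introduction}
The multi-matrix Harish-Chandra--Itzykson--Zuber integral,
\begin{equation}
\label{eqn:Multi}
I_N(z)=\int\limits_{U(N)^q}
\exp\Big(zN\sum_{u<v}J_{uv}\Tr\big(U_uA_uU_u^{-1}U_vA_vU_v^{-1}\big)\Big)
\,\mathrm{d}U_1\cdots\mathrm{d}U_q,
\end{equation}
is what remains of a Hermitian $q$-matrix model with bilinear interaction once
the eigenvalues are fixed. Here $A_1,\dots,A_q$ are real diagonal $N\times N$
matrices, the measure is Haar probability measure, and $J$ is a real symmetric
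matrix, which we view as a weighted graph. The planar approximation asks for
the large $N$ limit of the \emph{free energy}
\begin{equation*}
F_N(z)=\frac{1}{N^2}\log I_N(z).
\end{equation*}

The case $q=2$ is the classical integral \cite{IZ}. Goulden, Guay-Paquet and
Novak \cite{GGN} expanded its free energy in monotone Hurwitz numbers and
reduced convergence near $z=0$ to a non-vanishing statement, for which see
\cite{Novak}. For general $q$, convergence is known for small real $z$
\cite{CGM}. At arbitrary real $z$, the case $q=2$ is due to Guionnet and
Zeitouni \cite{GZ}. When $J$ is a tree, \eqref{eqn:Multi} is a product of
two-matrix integrals, and this is how Guionnet \cite{Guionnet} treated the
Ising, Potts and chain models.

A cycle destroys this factorization. Already the triangle presents a
difficulty. If $z^3J_{12}J_{13}J_{23}>0$, an auxiliary Gaussian matrix turns
the triangle into a star. If the sign is negative the triangle is
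\emph{frustrated}, the auxiliary matrix acquires an imaginary coupling, and the
results above do not apply.

We prove that $F_N(z)$ converges for all real $z$, with error $O(N^{-1/64})$
uniformly over bounded spectra, whenever $J$ has rank-width at most one. This
covers every triangle, and graphs with any number of cycles, such as the
complete multipartite graphs. The result is a case of
Theorem~\ref{thm:Main}, which also applies to series-parallel graphs and to
all quivers. In Section~\ref{sec:Convergence} we integrate over the
eigenvalues and obtain the planar limit of the corresponding matrix models with
non-convex potentials. We do not reach arbitrary graphs, and we do not give a
closed formula for the limit.

\section{The dimension comparison theorem}
A \emph{spectrum} of length $N$ is a weakly decreasing vector
$\lambda\in\R^N$. We identify it with its empirical measure, an element of the
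set $\Prob$ of compactly supported probability measures on $\R$. Put
\begin{equation*}
Q_\lambda(t)=\lambda_{\lceil Nt\rceil},\qquad
P_\lambda(t)=\int_0^tQ_\lambda(s)\,\mathrm{d}s .
\end{equation*}
We write $\dist$ for the Wasserstein distance $W_1$ on $\Prob$, so that
$\dist(\lambda,\nu)=\int_0^1|Q_\lambda-Q_\nu|$ for spectra of any two lengths.

Let $\Phi:\Prob\to\R$ be $L$-Lipschitz. For spectra $a,b$ of length $N$, with
corresponding diagonal matrices $A,B$, set
\begin{equation*}
G_N(a,b)=\frac{1}{N^2}\log\int\limits_{U(N)}
e^{N^2\Phi(\spec(A+UBU^{-1}))}\,\mathrm{d}U .
\end{equation*}

\begin{theorem}[Dimension Comparison Theorem]
\label{thm:Comparison}
There is an absolute constant $C$ with the following property. If
$N/2\le n\le 2N$, and $a,b\in[-1,1]^N$ and $\tilde a,\tilde b\in[-1,1]^n$ are
spectra, then
\begin{equation*}
|G_N(a,b)-G_n(\tilde a,\tilde b)|\le
L\dist(a,\tilde a)+L\dist(b,\tilde b)+C(1+L)N^{-1/64}.
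\end{equation*}
\end{theorem}

The proof occupies the rest of this section. We cut the hives which compute
$G_N$ into small windows, average neighbouring windows, and reassemble the
averages into hives of size $n$.

\subsection{Reductions}
Throughout the proof, $C$ and the constants in $O(\cdot)$ are absolute. Since
$|G_N(a,b)-\Phi(\delta_0)|\le 2L$, we may assume that $N$ is large. By symmetry
it is enough to bound $G_n$ from below. We use the parameters
\begin{equation*}
\delta=N^{-1/60},\quad \sigma=\delta^4,\quad \rho=\delta^{14},\quad
r=\delta^{-1},\quad m=\lceil\delta^{-6}\rceil,\quad
\ell=\lceil\delta^{-7}\rceil .
\end{equation*}

The $\ell^1$ distance between the spectra of two Hermitian matrices is at most
the trace norm of their difference \cite[Chapter III]{Bhatia}. Hence, for
spectra of the same length,
\begin{equation}
\label{eqn:Lipschitz}
|G_N(a,b)-G_N(a',b')|\le L\dist(a,a')+L\dist(b,b').
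\end{equation}
Subtracting $\delta i/N$ from $a_i$ and $b_i$ therefore costs $O(L\delta)$. From
now on, $a$ and $b$ have entries in $[-2,2]$ and consecutive gaps at least
$\delta/N$. We will find spectra $a',b'$ of length $n$ such that
\begin{equation}
\label{eqn:Goal}
\dist(a,a')+\dist(b,b')\le C\delta,\qquad
G_n(a',b')\ge G_N(a,b)-C(1+L)\delta\log N .
\end{equation}
Together with \eqref{eqn:Lipschitz} in dimension $n$, this proves the theorem.

\subsection{The hive formula}
Let $T=\{(s,t):0\le s\le t\le1\}$ and $T_N=NT\cap\Z^2$. Put
\begin{equation*}
v_1=(1,0),\qquad v_2=(0,1),\qquad v_3=(-1,-1),
\end{equation*}
and $\nabla_vh(u)=h(u+v)-h(u)$. The letter $D$ stands for any of the three
operators $\nabla_{v_i}\nabla_{v_j}$ with $i\ne j$, and $\partial_D$ for the
corresponding derivative $\partial_{v_i}\partial_{v_j}$. The four points
involved in $Dh(u)$ form a \emph{rhombus}.

\begin{definition}
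A \emph{hive} is a function $h:T_N\to\R$ such that $h(0,0)=0$ and $Dh\ge0$ on
every rhombus contained in $T_N$. Its boundary spectra $a,b,c$ are given by
\begin{gather*}
Na_j=h(0,j)-h(0,j-1),\qquad Nb_i=h(i,N)-h(i-1,N),\\
Nc_i=h(i,i)-h(i-1,i-1).
\end{gather*}
\end{definition}

Let $\Hive_N(a,b)$ be the polytope of hives with given $a$ and $b$. Its
coordinates are the values at the \emph{free sites} $1\le i\le j\le N-1$. We
write $|\cdot|$ for Lebesgue measure and $c(h)$ for the third spectrum of $h$.

The rhombus inequalities say that the piecewise linear extension of $h$ to $NT$,
again denoted $h$, is concave. They also say that $\nabla_{v_i}h$ increases in
each of the other two directions. Moving an edge to the boundary, we see that
every vertical difference of $h$ lies between two of the numbers $Na_j$, and
every horizontal difference lies between two of the numbers $Nb_i$. Thus the
functions
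\begin{equation}
\label{eqn:Rescaled}
x\mapsto N^{-2}h(Nx),\qquad x\in T,\quad h\in\Hive_N(a,b),
\end{equation}
are concave, bounded by $C$, and $C$-Lipschitz.

For a spectrum $\lambda$ of length $N$, define
\begin{equation*}
\Sigma(\lambda)=\frac{1}{N^2}\sum_{i<j}\log\frac{N(\lambda_i-\lambda_j)}{j-i}
\in[-\infty,\infty).
\end{equation*}
We use the following theorem of Knutson and Tao \cite{KT}, in the explicit form
of Coquereaux and Zuber \cite{CZ}; see also \cite[\S2]{NS}. If $a$ and $b$ have
distinct entries and $c=\spec(A+UBU^{-1})$, then $(Nc_1,\dots,Nc_{N-1})$ has
density $e^{N^2(\Sigma(c)-\Sigma(a)-\Sigma(b))}$ times the volume of the
polytope of hives with boundary spectra $a,b,c$. Consequently
\begin{equation}
\label{eqn:HiveFormula}
e^{N^2G_N(a,b)}=\int\limits_{\Hive_N(a,b)}
e^{N^2(\Phi(c(h))+\Sigma(c(h))-\Sigma(a)-\Sigma(b))}\,\mathrm{d}h .
\end{equation}

\subsection{Two estimates on spectra}

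\begin{lemma}
\label{lem:Concave}
If the spectra $\lambda,\nu$ have entries bounded by $R$ and
$\|P_\lambda-P_\nu\|_\infty\le\eta$, then $\dist(\lambda,\nu)\le\sqrt{6R\eta}$.
\end{lemma}

\begin{proof}
The function $Q_\lambda-Q_\nu$ is bounded by $2R$ and has total variation at
most $4R$. Integration by parts gives $\int_0^1(Q_\lambda-Q_\nu)^2\le6R\eta$,
and the claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}
\label{lem:Vandermonde}
Let $\lambda,\nu$ be spectra with lengths in $[N/2,2N]$. Suppose that $\nu$ has
length $k$ and consecutive gaps at least $\gamma/k$. Then, for
$N^{-1}\le\kappa\le1$,
\begin{equation*}
\Sigma(\lambda)\le\Sigma(\nu)+\frac{\dist(\lambda,\nu)}{\kappa}
+2\sqrt{\frac{\kappa}{\gamma}}+C\frac{\log N}{N}.
\end{equation*}
\end{lemma}

\begin{proof}
Put
\begin{equation*}
E(\lambda)=\frac12\int_0^1\!\int_0^1
\log\big(|Q_\lambda(s)-Q_\lambda(t)|+\kappa\big)\,\mathrm{d}s\,\mathrm{d}t .
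\end{equation*}
Then $E(\lambda)\le E(\nu)+\dist(\lambda,\nu)/\kappa$. We have
$k^{-2}\sum_{i<j\le k}\log\frac{j-i}{k}=-\frac34+O(k^{-1}\log k)$, and the terms
$i=j$ contribute $O(N^{-1}\log N)$ to $E$. Hence
$\Sigma(\lambda)\le E(\lambda)+\frac34+O(N^{-1}\log N)$, while
\begin{equation*}
E(\nu)+\frac34\le\Sigma(\nu)+\frac{1}{k^2}\sum_{i<j}
\log\Big(1+\frac{\kappa k}{\gamma(j-i)}\Big)+O\Big(\frac{\log N}{N}\Big).
\end{equation*}
Since $\log(1+t)\le\sqrt t$, the middle term is at most $2\sqrt{\kappa/\gamma}$.
\end{proof}

\subsection{Localization}
Bronshtein's theorem \cite{Bronshtein} states that a uniformly bounded,
uniformly Lipschitz family of concave functions on a compact convex planar
domain can be covered by $e^{O(1/\eta)}$ sup-norm balls of radius $\eta$. Apply
it to the family \eqref{eqn:Rescaled} with $\eta=r/(2N^2)$. We find that
$\Hive_N(a,b)$ is covered by at most $e^{C\delta N^2}$ convex sets of the form
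\begin{equation*}
K=\{h\in\Hive_N(a,b):\|h-h_0\|_\infty\le r\},\qquad h_0\in\Hive_N(a,b).
\end{equation*}
Fix the set $K$, with centre $h_0$, which contributes most to
\eqref{eqn:HiveFormula}. Then
\begin{equation}
\label{eqn:Upper}
G_N(a,b)\le\frac{\log|K|}{N^2}
+\sup_{h\in K}\big(\Phi(c(h))+\Sigma(c(h))\big)-\Sigma(a)-\Sigma(b)+C\delta .
\end{equation}

\subsection{A smooth hive of size $n$}
Fix a smooth probability density $\psi$ supported in the unit disc, and let
$\psi_\rho(x)=\rho^{-2}\psi(x/\rho)$. For $x\in\R^2$ and $u\in\Z^2$, put
\begin{equation*}
p_x(u)=\int_{(u+[0,1]^2)/N}\psi_\rho(x-x')\,\mathrm{d}x' ,
\qquad
Sk(x)=\sum_up_x(u)k(u),
\end{equation*}
where $k$ is any function on $T_N$, extended by zero. The weights satisfy
\begin{equation}
\label{eqn:Weights}
\sum_up_x(u)=1,\qquad \int p_x(u)\,\mathrm{d}x=\frac{1}{N^2},\qquad
\sum_up_x(u)k(u+y)=Sk\Big(x+\frac yN\Big),
\end{equation}
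and the derivatives of $Sk$ of order $j\le3$ are $O(\rho^{-j}\|k\|_\infty)$.

Let $f=N^{-2}Sh_0$. Its derivatives of order $j\le 3$ are $O(\rho^{-j})$. Since
$\ell\rho^{-3}/N=O(\delta^{11})$, Taylor's formula and \eqref{eqn:Weights} give
\begin{equation}
\label{eqn:AverageHessian}
\sum_up_x(u)\,Dh_0(u+y)=\partial_Df(x)+O(\delta^{11}),
\qquad \|y\|_\infty\le2\ell .
\end{equation}

Let $\pi$ be the homothety with ratio $\omega=1-20\rho$ centred at the centroid
of $T$. The triangle $\pi T$ lies at distance at least $4\rho$ from
$\partial T$. For $x\in\pi T$, the left side of \eqref{eqn:AverageHessian}
therefore involves only rhombi inside $T_N$, and so
\begin{equation}
\label{eqn:AlmostConcave}
\partial_Df\ge-C\delta^{11}\quad\text{on }\pi T .
\end{equation}
The same argument with first differences shows that $f$ has gradient $O(1)$ on
$\pi T$. Moreover $f(\pi x)=N^{-2}h_0(Nx)+O(\rho)$ for $x\in T$, because the
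functions \eqref{eqn:Rescaled} are Lipschitz.

The quadratic form $g(s,t)=-s^2+st-t^2$ satisfies $Dg=1$ and
$\nabla_{v_i}^2g=-2$. Define $H:T_n\to\R$ by
\begin{equation*}
H(w)=\frac{n^2}{\omega^2}\Big(f\big(\pi(w/n)\big)-f\big(\pi(0)\big)\Big)+\sigma g(w).
\end{equation*}
Then $H(0,0)=0$, and
\begin{align}
\label{eqn:BackgroundHessian}
DH(w)&=\partial_Df\big(\pi(w/n)\big)+\sigma+O(\delta^{11}),\\
\label{eqn:BackgroundShape}
n^{-2}H(w)&=N^{-2}h_0(Nw/n)+\sigma g(w/n)+O(\rho).
\end{align}
The term $\sigma$ in \eqref{eqn:BackgroundHessian} is the slack which will
absorb all gluing errors.

\subsection{Averaging windows}
Consider the squares
\begin{equation*}
W=\{0,\dots,\ell-1\}^2\subset W^+=\{-m,\dots,\ell-1+m\}^2 .
\end{equation*}
Let $\Pi$ denote restriction from $W^+$ to $W$, and let
$\Box=[-\sigma/8,\sigma/8]^W$. Call $u\in\Z^2$ \emph{admissible} if $u+W^+$
lies in the interior of $NT$. For such $u$, put
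\begin{equation*}
K_u=\big\{(h-h_0)(u+\cdot)|_{W^+}:h\in K\big\},\qquad
V(u)=\frac{1}{\ell^2}\log|\Pi K_u+\Box| ,
\end{equation*}
and put $V(u)=0$ for all other $u$. The set $K_u$ is a nonempty compact convex
subset of $[-r,r]^{W^+}$. Hence $\log(\sigma/4)\le V(u)\le\log(3r)$, and
$|V|\le C\log N$.

As $u$ runs over the admissible points in one residue class modulo $\ell\Z^2$,
the squares $u+W$ are disjoint sets of free sites. Thus $|K|$ is at most the
product of the volumes $|\Pi K_u|$, times a factor $2r$ for each uncovered free
site. Take logarithms and average over the $\ell^2$ classes. The average number
of uncovered sites is $O(\ell N)$, so by \eqref{eqn:Weights}
\begin{equation}
\label{eqn:VolumeUpper}
\frac{\log|K|}{N^2}\le\frac{1}{N^2}\sum_uV(u)+C\delta
=\int_{\R^2}SV(x)\,\mathrm{d}x+C\delta .
\end{equation}

For $x\in\pi T$, every $u$ with $p_x(u)>0$ is admissible. We may therefore form
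the Minkowski average
\begin{equation*}
K(x)=\sum_up_x(u)K_u .
\end{equation*}
We have $\Pi K(x)+\Box=\sum_up_x(u)(\Pi K_u+\Box)$, so the Brunn--Minkowski
inequality gives
\begin{equation}
\label{eqn:BM}
\log|\Pi K(x)+\Box|\ge\ell^2SV(x).
\end{equation}
An element $\xi\in K(x)$ has the form $\xi(y)=\sum_up_x(u)(h_u-h_0)(u+y)$, where
each $h_u$ is a hive in $K$. Since $Dh_u\ge0$, equation
\eqref{eqn:AverageHessian} yields
\begin{equation}
\label{eqn:WindowHessian}
|\xi|\le r,\qquad D\xi\ge-\partial_Df(x)-C\delta^{11}
\end{equation}
on every rhombus in $W^+$. The lower bound does not depend on the position of
the rhombus, and this is the purpose of averaging.

\subsection{Gluing}
Let $\mathcal W$ be the set of $w\in(\ell+2m)\Z^2$ such that $w+W^+$ lies in the
interior of $nT$. These windows are disjoint. Put $x_w=\pi(w/n)$ and
\begin{equation*}
\chi(y)=\max\Big\{0,\,1-\frac{2}{m}\min_{y'\in W}\|y-y'\|_\infty\Big\}.
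\end{equation*}
Let $K'$ be the set of all functions on $T_n$ of the form
\begin{equation*}
h'=H+\sum_{w\in\mathcal W}(\chi\xi_w)(\cdot-w)+\zeta ,
\end{equation*}
where $\xi_w\in K(x_w)$, and $\zeta$ is supported on the free sites with
$|\zeta|\le\sigma/8$.

\emph{Every $h'\in K'$ is a hive.} Always $D\zeta\ge-\sigma/2$. If a rhombus
lies in no window, all the cutoffs vanish on it, and
$DH\ge\sigma-C\delta^{11}$ by \eqref{eqn:AlmostConcave} and
\eqref{eqn:BackgroundHessian}. Now take a rhombus in $w+W^+$ with base point
$w+y$. The function $\chi$ is $(2/m)$-Lipschitz, so
\begin{equation*}
D(\chi\xi_w)(y)=\chi(y)D\xi_w(y)+O(r/m),\qquad r/m\le\delta^5 .
\end{equation*}
Also $DH(w+y)=\partial_Df(x_w)+\sigma+O(\delta^{11})$. Using
\eqref{eqn:WindowHessian} and then \eqref{eqn:AlmostConcave}, we obtain
\begin{equation*}
Dh'(w+y)\ge\frac{\sigma}{2}+(1-\chi(y))\,\partial_Df(x_w)-C\delta^5
\ge\frac{\delta^4}{2}-C\delta^5\ge0 .
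\end{equation*}
All elements of $K'$ agree with $H$ on the left and top sides. Hence
$K'\subset\Hive_n(a',b')$ for one pair of spectra $a',b'$.

\emph{The set $K'$ is large.} Its projection to the union of the squares $w+W$
is a translate of $\prod_w(\Pi K(x_w)+\Box)$. Each fibre of this projection
contains a cube of side $\sigma/4$ in the remaining free coordinates, of which
there are $O(n^2(m/\ell+\ell/n))=O(\delta n^2)$. By Fubini's theorem and
\eqref{eqn:BM},
\begin{equation*}
\frac{\log|K'|}{n^2}\ge\frac{\ell^2}{n^2}\sum_{w\in\mathcal W}SV(x_w)-C\delta\log N .
\end{equation*}
The points $x_w$ lie on a square grid of mesh $s=\omega(\ell+2m)/n$, and
$\ell^2/n^2=s^2(1+O(\delta))$. The corresponding grid squares cover the support
of $SV$ apart from a set of area $O(\rho)$. The function $SV$ is $O(\log N)$,
and its gradient is $O(\rho^{-1}\log N)$. Since $\rho+s/\rho=O(\delta)$, the sum
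above is a Riemann sum for $\int SV$ with error $O(\delta\log N)$. With
\eqref{eqn:VolumeUpper}, this gives
\begin{equation}
\label{eqn:Volumes}
\frac{\log|K'|}{n^2}\ge\frac{\log|K|}{N^2}-C\delta\log N .
\end{equation}

\subsection{The boundary terms}
Let $h\in K$ and $h'\in K'$ be arbitrary, and write $c=c(h)$ and $c'=c(h')$.
The entries of $a',b',c'$ are $O(1)$, because $f$ has gradient $O(1)$ on
$\pi T$. As $v_1+v_2+v_3=0$, the bound \eqref{eqn:AlmostConcave} implies
$\partial_{v_i}^2f\le C\delta^{11}$ on $\pi T$. The second differences of $h'$
along each side of $T_n$ are thus at most
$-2\sigma+\sigma/2+C\delta^{11}\le-\sigma$. So $a',b',c'$ have consecutive gaps
at least $\sigma/n$.

Restricting \eqref{eqn:BackgroundShape} to the three sides, and using
$r/N^2\le\rho$, we find that up to errors $O(\rho)$,
\begin{equation*}
P_{a'}(t)=P_a(t)-\sigma t^2,\quad
P_{b'}(t)=P_b(t)+\sigma t-\sigma t^2,\quad
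P_{c'}(t)=P_c(t)-\sigma t^2 .
\end{equation*}
For $\lambda$ of length $N$, put $\lambda^\sigma_i=\lambda_i-\sigma(2i-1)/N$, so
that $P_{\lambda^\sigma}(t)=P_\lambda(t)-\sigma t^2+O(N^{-2})$. By
Lemma~\ref{lem:Concave}, the distances from $a^\sigma$, $b^\sigma+\sigma$,
$c^\sigma$ to $a'$, $b'$, $c'$ respectively are $O(\sqrt\rho)=O(\delta^7)$. In
particular,
\begin{equation}
\label{eqn:Close}
\dist(a,a')+\dist(b,b')+\dist(c,c')\le C\delta^4 .
\end{equation}

Apply Lemma~\ref{lem:Vandermonde} to $(\lambda,\nu)=(a',a)$ and $(b',b)$, with
$\gamma=\delta$ and $\kappa=\delta^3$. This gives
\begin{equation*}
\Sigma(a')\le\Sigma(a)+C\delta,\qquad\Sigma(b')\le\Sigma(b)+C\delta .
\end{equation*}
Passing from $c$ to $c^\sigma$ increases every gap. Applying
Lemma~\ref{lem:Vandermonde} to $(c^\sigma,c')$, with $\gamma=\delta^4$ and
$\kappa=\delta^6$, we get
\begin{equation*}
\Sigma(c)\le\Sigma(c^\sigma)\le\Sigma(c')+C\delta .
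\end{equation*}
Finally, $\Phi(c)\le\Phi(c')+CL\delta$ by \eqref{eqn:Close}.

Now restrict the integral \eqref{eqn:HiveFormula} for $G_n(a',b')$ to $K'$, and
compare it with \eqref{eqn:Upper} term by term, using \eqref{eqn:Volumes} and
the inequalities just obtained. The result is \eqref{eqn:Goal}, and
Theorem~\ref{thm:Comparison} follows. \qed

\begin{remark}
The closest earlier result is that of Narayanan and Sheffield \cite{NS}. They
proved a large deviation principle for $\spec(A+UBU^{-1})$ when $a$ and $b$
discretize fixed strongly decreasing profiles, with rate function given by a
surface tension. Bounds which match at certain measures had been obtained in
\cite{BGH}. The use of Bronshtein's theorem and of Brunn--Minkowski convexity
for hives comes from \cite{NS}, and cutting a random surface into patches goes
back to \cite{CKP}. By comparing two finite sizes we avoid the surface tension,
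and obtain an error bound which is uniform over all bounded spectra.
\end{remark}

\section{Acyclic schemes and their free energies}
Theorem~\ref{thm:Comparison} concerns two matrices. Its uniformity allows us to
iterate it, feeding the random spectrum produced at one stage into the next.

\subsection{One step}

\begin{corollary}
\label{cor:OneStep}
For each $L$-Lipschitz $\Phi$ there is a function $G(\mu,\nu;\Phi)$ on
$\Prob^2$, which is $L$-Lipschitz in each of $\mu$ and $\nu$, such that
\begin{equation*}
|G_N(a,b)-G(a,b;\Phi)|\le C(1+LR)N^{-1/64}
\end{equation*}
for all spectra $a,b\in[-R,R]^N$. Moreover,
$|G(\mu,\nu;\Phi)-G(\mu,\nu;\Phi')|\le\|\Phi-\Phi'\|_\infty$.
\end{corollary}

\begin{proof}
By rescaling we may take $R=1$. Let $\mu^{(N)}$ be the spectrum obtained by
averaging the decreasing quantile function of $\mu$ over $N$ equal intervals.
Then $\dist(\mu^{(N)},\mu)\le2/N$. By Theorem~\ref{thm:Comparison}, the numbers
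$g_N=G_N(\mu^{(N)},\nu^{(N)})$ satisfy $|g_N-g_n|\le C(1+L)N^{-1/64}$ for
$N\le n\le2N$. Summing over dyadic scales, we see that $g_N$ converges at the
stated rate. Call the limit $G(\mu,\nu;\Phi)$. If $\mu$ is the empirical
measure of a spectrum $a$ of length $N$, then $\mu^{(N)}=a$, which gives the
error bound. The two continuity properties hold for $G_N$ and pass to the limit.
\end{proof}

\subsection{Iteration}

\begin{definition}
An \emph{acyclic scheme} builds a list of Hermitian matrices as follows. The
list begins with $Y_v=U_vA_vU_v^{-1}$ for $1\le v\le q$, each forming its own
\emph{cluster}. A \emph{step} selects two listed matrices $Y_i,Y_j$ in
different clusters and two Lipschitz functions $\alpha,\beta:\R\to\R$. It appends
\begin{equation*}
\alpha(Y_i)+\beta(Y_j)
\end{equation*}
to the list, and merges the two clusters and the new matrix into one cluster.
Listed matrices remain available for later steps.
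\end{definition}

Fix a scheme, independent of $N$, with final list $Y_1,\dots,Y_k$. For
$\Phi:\Prob^k\to\R$ and initial spectra $a_v=\spec A_v$, define
\begin{equation*}
F_N(a_1,\dots,a_q)=\frac{1}{N^2}\log\int\limits_{U(N)^q}
e^{N^2\Phi(\spec Y_1,\dots,\spec Y_k)}\,\mathrm{d}U_1\cdots\mathrm{d}U_q .
\end{equation*}

\begin{theorem}
\label{thm:Main}
For every acyclic scheme and every Lipschitz $\Phi$, there is a Lipschitz
function $F:\Prob^q\to\R$ such that
\begin{equation*}
|F_N(a_1,\dots,a_q)-F(a_1,\dots,a_q)|\le C'N^{-1/64}
\end{equation*}
for all $N\ge1$ and all spectra $a_v\in[-R,R]^N$. The constant $C'$ depends only
on the scheme, on $R$, and on the Lipschitz constant of $\Phi$.
\end{theorem}

\begin{proof}
We use induction on the number of steps. If there are none, take $F=\Phi$.
Otherwise, let $Y_k=\alpha(Y_i)+\beta(Y_j)$ be the last step, and consider the
cluster of $Y_j$ just before this step. Replace $U_v$ by $UU_v$ for every
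initial matrix $Y_v$ in that cluster, where $U$ is a fixed unitary matrix. This
preserves Haar measure, conjugates each matrix of the cluster by $U$, and leaves
the other clusters unchanged. The spectra of $Y_1,\dots,Y_{k-1}$ stay the same,
while $Y_k$ becomes $\alpha(Y_i)+U\beta(Y_j)U^{-1}$.

Now average over $U$ and apply Corollary~\ref{cor:OneStep}. All listed matrices
have norm bounded in terms of $R$ and the scheme. Hence, at the cost of a
uniform error $O(N^{-1/64})$ in $F_N$, we may delete the last step and replace
$\Phi$ by
\begin{equation*}
\Psi(\mu_1,\dots,\mu_{k-1})=
G\big(\alpha_*\mu_i,\ \beta_*\mu_j;\ \Phi(\mu_1,\dots,\mu_{k-1},\cdot)\big).
\end{equation*}
By the continuity properties in Corollary~\ref{cor:OneStep}, $\Psi$ is
Lipschitz, with constant controlled by those of $\Phi,\alpha,\beta$. The
induction hypothesis applies to $\Psi$.
\end{proof}

\begin{remark}
Since the listed matrices are bounded, $\Phi$ may include terms
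$N^{-1}\Tr\varphi(Y_i)$ for any locally Lipschitz $\varphi$, and in particular
for any polynomial. It suffices to modify $\varphi$ outside a large interval.
\end{remark}

\section{Integrals on graphs with cycles}
We now exhibit three families of integrals which arise from acyclic schemes,
although their interaction graphs contain cycles.

\subsection{Bilinear interactions}
We say that $J$ has \emph{rank-width at most one} if there is a rooted binary
tree with leaves $1,\dots,q$ such that, for the set $X$ of leaves below any
node, the block $J[X,X^c]$ has rank at most one over $\R$.

Every $3\times3$ matrix has this property. It is preserved by attaching a
pendant vertex with any weight, and by duplicating a vertex with any weight
between the two copies. Indeed, one splits the old leaf into two, and each old
block gains a zero or repeated row or column. By \cite{BM}, these operations
generate all connected distance-hereditary graphs, among them all trees and all
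complete multipartite graphs. The sign of $z$ is arbitrary, so antiferromagnets
are included.

\begin{theorem}
\label{thm:Bilinear}
Suppose that $J$ has rank-width at most one. For each real $z$ there is a
continuous function $F(z;\cdot)$ on $q$-tuples of probability measures on
$[-R,R]$ such that the free energy of \eqref{eqn:Multi} satisfies
\begin{equation*}
F_N(z)=F(z;\spec A_1,\dots,\spec A_q)+O(N^{-1/64}),
\end{equation*}
uniformly for $\|A_v\|\le R$ and for $z$ in bounded subsets of $\R$.
\end{theorem}

\begin{proof}
For each node $X$, let $e^X\in\R^X$ be a nonzero column of $J[X,X^c]$, or zero
if there is none. Put $M_X=\sum_{v\in X}e^X_vY_v$. Suppose that $X$ has children
$X_1,X_2$. By the rank condition and the symmetry of $J$, there are real numbers
$s,t,\gamma_X$ such that
\begin{equation*}
e^X=(se^{X_1},te^{X_2}),\qquad J[X_1,X_2]=\gamma_X\,e^{X_1}(e^{X_2})^{\mathsf T}.
\end{equation*}
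Each pair of leaves is separated at exactly one internal node, so
\begin{equation*}
\sum_{u<v}J_{uv}\Tr Y_uY_v=\sum_X\gamma_X\Tr M_{X_1}M_{X_2}.
\end{equation*}

We build a scheme from the leaves upwards, in such a way that each $M_X$ is a
scalar multiple of a listed matrix in the cluster generated by $X$. At the node
$X$, append $sM_{X_1}+tM_{X_2}$ if $st\ne0$, and append $M_{X_1}+M_{X_2}$
otherwise. In the first case $M_X$ is the new matrix, and in the second it is a
multiple of $M_{X_1}$ or $M_{X_2}$. In both cases, polarization expresses
$\Tr M_{X_1}M_{X_2}$ as a linear combination of traces of squares of listed
matrices. Theorem~\ref{thm:Main} now applies.
\end{proof}

\subsection{Gradient interactions}
Let $\Gamma$ be a connected simple graph with no $K_4$ minor, and let $\tau$ be
a spanning tree. Place a Hermitian matrix $B_v$ at each vertex, with $B_v=0$ at
a root. Take the differences $B_u-B_v$ along the edges of $\tau$ as the initial
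matrices. We claim that some acyclic scheme lists, up to sign, the differences
along all edges of $\Gamma$. Theorem~\ref{thm:Main} then applies to every action
\begin{equation*}
N\sum_{uv\in\Gamma}\Tr\varphi_{uv}(B_u-B_v)
\end{equation*}
with locally Lipschitz edge potentials $\varphi_{uv}$.

By \cite{WC} we may add edges until $\Gamma$ is a $2$-tree, that is, a graph
built from one edge by repeatedly joining a new vertex to both ends of an
existing edge. We use induction on the number of vertices, assuming only that
the differences along $\tau$ are listed in distinct clusters. Let $v$ be the last
vertex added, with neighbours $u$ and $u'$. If $vu\in\tau$ and $vu'\notin\tau$,
treat $\Gamma-v$ first and then append $(B_v-B_u)+(B_u-B_{u'})$. If both edges
lie in $\tau$, first append $(B_u-B_v)+(B_v-B_{u'})$, and then treat $\Gamma-v$
with the spanning tree $(\tau-v)+uu'$. This proves the claim.

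\subsection{Quivers}
Consider any finite quiver, with loops and multiple arrows allowed. To each
arrow $e$ attach a complex matrix $Z_e=U_e\Lambda_eU_e'$, where $\Lambda_e\ge0$
is diagonal and $U_e,U_e'$ are independent Haar unitary matrices. The
\emph{moment map} at a vertex $v$ is
\begin{equation*}
M_v=\sum_{e\text{ enters }v}Z_eZ_e^*-\sum_{e\text{ leaves }v}Z_e^*Z_e .
\end{equation*}
The matrices $Z_eZ_e^*$ and $Z_e^*Z_e$ are independent Haar conjugates of
$\Lambda_e^2$, and each of them occurs in exactly one $M_v$. Adding up the terms
of each $M_v$ one at a time is therefore an acyclic scheme. So
Theorem~\ref{thm:Main} applies to every action $N\sum_v\Tr\varphi_v(M_v)$, with
no restriction on the underlying graph. For a single loop $Z=B_1+iB_2$, the
moment map is the commutator $-2i[B_1,B_2]$.

\section{Convergence of the free energy}
\label{sec:Convergence}

\subsection{Integration over the eigenvalues}
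Now let the initial spectra $a=(a_1,\dots,a_q)$ be random and independent of the
$U_v$. We assume the following.
\begin{enumerate}
\item The $q$-tuple of empirical measures satisfies a large deviation principle
in the weak topology, with speed $N^2$ and good rate function $\mathcal I$.
\item For some $\gamma>0$, we have
$\E\exp\big(\gamma N\sum_{v,i}a_{v,i}^4\big)\le e^{O(N^2)}$.
\end{enumerate}
Both conditions hold for independent Hermitian matrices with densities
proportional to $e^{-N\Tr V_v(B_v)}$, where each $V_v$ is any real polynomial of
even degree at least four with positive leading coefficient
\cite[Theorem 2.6.1]{AGZ}. They also hold for the spectra of $Z_eZ_e^*$ and
$Z_e^*Z_e$ when the $Z_e$ are independent with densities proportional to
$e^{-N\Tr V_e(Z_e^*Z_e)}$, for such polynomials $V_e$ \cite[\S5.5]{HP}.

\begin{theorem}
\label{thm:Models}
Fix an acyclic scheme, and let $\Phi$ be the sum of a Lipschitz function and a
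linear combination of the second moments of its arguments. Then the limit $F$ of
Theorem~\ref{thm:Main} extends continuously in $W_2$ to measures with finite
second moment, and
\begin{equation*}
\lim_{N\to\infty}\frac{1}{N^2}\log\E\,e^{N^2\Phi(\spec Y_1,\dots,\spec Y_k)}
=\sup_{\mu}\big(F(\mu)-\mathcal I(\mu)\big).
\end{equation*}
In particular, let $J$ have rank-width at most one, let the $V_v$ be as above,
and put
\begin{equation*}
\mathcal Z_N(z)=\int\exp\Big(-N\sum_v\Tr V_v(B_v)
+zN\sum_{u<v}J_{uv}\Tr B_uB_v\Big)\prod_v\mathrm{d}B_v .
\end{equation*}
Then $N^{-2}\log(\mathcal Z_N(z)/\mathcal Z_N(0))$ converges for every real $z$.
\end{theorem}

\begin{proof}
Constants in this proof depend on the scheme, on $\Phi$, and on the law of $a$.
Write $\|a\|^2=N^{-1}\sum_{v,i}a_{v,i}^2$. A Lipschitz function of a Hermitian
matrix is Lipschitz in the Hilbert--Schmidt norm. Together with the
Hoffman--Wielandt inequality, this gives
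\begin{equation*}
|F_N(a)-F_N(a')|\le C(1+\|a\|+\|a'\|)\|a-a'\|,\qquad
|F_N(a)|\le C(1+\|a\|^2).
\end{equation*}
The same bounds pass to $F$, with $W_2$ in place of the norm, and they provide
the extension.

Let $\mathcal K_t$ be the set of $q$-tuples of measures whose fourth moments sum
to at most $t$. It is compact for $W_2$. On $\mathcal K_t$, clipping the spectra
to $[-R,R]$ moves $a$ by at most $\sqrt t/R$. Theorem~\ref{thm:Main} therefore
shows that $F_N-F\to0$ uniformly on $\mathcal K_t$.

By (2), the event $a\notin\mathcal K_t$ has probability at most
$e^{-N^2(\gamma t-C)}$. So the laws are exponentially tight for $W_2$, the
function $\mathcal I$ is infinite outside $\bigcup_t\mathcal K_t$, and the large
deviation principle holds in the $W_2$ topology \cite[Corollary 4.2.6]{DZ}.
Also by (2), $\E e^{2N^2|F_N(a)|}$ and $\E e^{2N^2|F(a)|}$ are at most
$e^{CN^2}$. By the Cauchy--Schwarz inequality, the event $a\notin\mathcal K_t$
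contributes negligibly to both $\E e^{N^2F_N(a)}$ and $\E e^{N^2F(a)}$ when $t$
is large. These two expectations thus have the same exponential growth rate,
which Varadhan's lemma \cite[Theorem 4.3.1]{DZ} identifies as
$\sup(F-\mathcal I)$. For the last assertion, use the scheme constructed in the
proof of Theorem~\ref{thm:Bilinear}.
\end{proof}

\begin{remark}
Theorem~\ref{thm:Models} also covers the gradient and quiver models of the
previous section, with polynomial confining potentials on the spanning tree or
on the arrows, and with Lipschitz plus quadratic interactions. Convergence was
previously known for small perturbations \cite{CGM}, for uniformly convex
potentials \cite{Jekel}, and for models which reduce to two-matrix integrals
\cite{Guionnet}. We are not aware of an earlier convergence theorem for the
frustrated three-matrix model with general potentials at all couplings.
\end{remark}

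\subsection{Complex couplings}
For $q=2$ and $z$ near the origin, \cite{GGN} shows that non-vanishing implies
convergence. The normal family argument used there now extends to larger graphs
and to arbitrary domains.

\begin{theorem}
Let $J$ have rank-width at most one, and suppose that the $A_v$ are uniformly
bounded with weakly convergent spectra. Let $\Omega\subset\mathbb C$ be a simply
connected domain containing $0$, on which $I_N$ has no zeros for large $N$. Then
the branch of $F_N$ with $F_N(0)=0$ converges locally uniformly on $\Omega$.
\end{theorem}

\begin{proof}
We have $|I_N(z)|\le e^{C|z|N^2}$, so the holomorphic functions $e^{F_N}$ are
locally uniformly bounded on $\Omega$. By Theorem~\ref{thm:Bilinear} they
converge on a real interval around $0$. By Vitali's theorem they converge
locally uniformly on $\Omega$. The limit equals $1$ at the origin, so it has no
zeros by Hurwitz's theorem, and we may take logarithms.
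\end{proof}

\subsection{Remarks on the acyclicity hypothesis}
The hypothesis is used exactly once, in the proof of Theorem~\ref{thm:Main}, to
rotate one cluster independently of another. It fails for the integral
\eqref{eqn:Multi} on a $5$-cycle, and for the gradient model on $K_4$. Our method
says nothing about these two cases. It is also specific to the unitary group,
because it relies on \eqref{eqn:HiveFormula}. We have made no attempt to
optimize the exponent $1/64$.

\subsection{A conjecture}
The hive model records the spectra of the listed matrices, but not their joint
distribution. We expect that the joint distribution also has a limit, at least
in the basic frustrated case.

\begin{conjecture}
Let $q=3$, $J_{12}=J_{13}=J_{23}=-1$ and $z>0$, and suppose that the $A_v$ are
uniformly bounded with weakly convergent spectra. Under the Gibbs measure
defined by \eqref{eqn:Multi}, the normalized trace of every word in the matrices
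$U_vA_vU_v^{-1}$ converges in probability to a constant.
\end{conjecture}

\end{document}
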